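\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\eps{\varepsilon}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}

\title[The third eigenvalue of a plane membrane]{A nearly optimal bound for the ratio of the\\ third to the first eigenvalue of a plane membrane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the classical problem of finding how large the ratio $\lambda_3/\lambda_1$ can be for the Dirichlet Laplacian on a plane set. Theorem~\ref{main} states that every open set $\Omega\subseteq\R^2$ of finite measure satisfies
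\[
\lambda_3(\Omega)\leq \frac{13}4\,\lambda_1(\Omega)\,.
\]
The value $35/11=3.18\ldots$ is attained by a rectangle, and the optimal constant is conjectured to be about $3.202$. The bound proved by Ashbaugh and Benguria in 1996 is $3.831\ldots$, and the recent solution of the Payne--P\'olya--Weinberger conjecture for $(\lambda_2+\lambda_3)/\lambda_1$ lowers it to about $3.62$. The proof uses no rearrangement, and all its computations can be checked by hand.
\end{abstract}

\maketitle

\section{Introduction}

The ratios between the eigenvalues $\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\dots$ of the Dirichlet Laplacian do not depend on the size of the set $\Omega\subseteq\R^2$, and Payne, P\'olya and Weinberger~\cite{ppw} discovered in the 1950s that they admit bounds which do not depend on its shape either. Several of the optimal bounds are known today. Ashbaugh and Benguria~\cite{ab92} proved that $\lambda_2/\lambda_1$ cannot exceed its value $K=2.5387\ldots$ on a disk. Huang, Song, Zhou and Zou~\cite{hszz1} have recently extended this to all the ratios $\lambda_{m+1}/\lambda_m$. Moreover,
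\begin{equation}\label{sum}
\lambda_2(\Omega)+\lambda_3(\Omega)\leq 2K\lambda_1(\Omega)\,,
\end{equation}
see~\cite{hszz2} and the works of Tanaka and of Chen and Yang discussed there. In all these results the optimal sets are disks, or unions of disks.

The situation is different for the constant
\[
Y^*:=\sup\bigg\{\frac{\lambda_3(\Omega)}{\lambda_1(\Omega)}:\ \Omega\subseteq\R^2 \hbox{ open},\ 0<|\Omega|<\infty\bigg\}\,,
\]
whose determination is a long-standing open problem, see~\cite{a,h,ly}. Here the disk is far from optimal, since the rectangle with sides $\sqrt 8$ and $\sqrt 3$ has $\lambda_3/\lambda_1=35/11$. After contributions by Brands~\cite{br}, Hile and Protter~\cite{hp}, Marcellini~\cite{ma} and others, Ashbaugh and Benguria~\cite{ab96} arrived at
\begin{equation}\label{old}
3.1818\ldots=\frac{35}{11}\leq Y^*\leq 3.831\ldots
\end{equation}
Levitin and Yagudin~\cite{ly} then showed that the rectangle is not optimal. On the basis of computations on more than $65000$ domains, they conjectured that the maximizer is close to a certain dumbbell, whose ratio is about $3.202$. The purpose of this paper is to prove an upper bound which exceeds this value by only $1.5\%$.

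\begin{theorem}\label{main}
Let $\Omega\subseteq\R^2$ be a nonempty open set of finite measure. Then
\begin{gather}
\lambda_3(\Omega)\leq \frac{13}4\,\lambda_1(\Omega)\,,\label{est31}\\
\lambda_6(\Omega)\leq \frac{13}4\,\lambda_2(\Omega)\,.\label{est62}
\end{gather}
In neither inequality can $13/4$ be replaced by a number smaller than $35/11$. In particular, $3.18<Y^*\leq 3.25$.
\end{theorem}

A few words on the proof are in order. We use competitors of the form $fu_1$ and $gu_1$, where $u_1$ is a first eigenfunction. This device goes back to~\cite{ppw}. It is very effective when the multipliers $f$ and $g$ are quotients of eigenfunctions of a ball, as in~\cite{ab92} or, for higher eigenvalues, in~\cite[Lemma~3.1]{mp}. In our problem, however, there is no explicit candidate optimal set from which to take the quotients. We therefore regard the multipliers as unknowns, and we require them to satisfy an inequality between quadratic forms on the whole plane, in which $\Omega$ does not appear. For a suitable ansatz this inequality reduces to an ordinary differential inequality of Riccati type, of which we exhibit a piecewise polynomial solution.\par

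The second difficulty is that both competitors must be orthogonal to the first two eigenfunctions. These are four conditions, while the rigid motions of the plane provide three parameters. The missing one is gained by folding the multipliers across a line. The two parts of the argument fit together because our solution of the Riccati inequality is nonnegative, so that a fold always contributes a term with the favourable sign, wherever it is placed.\par

We stress that Theorem~\ref{main} does not give the exact value of $Y^*$, nor the existence of an optimal set, and these questions remain open. It reduces the length of the interval in~(\ref{old}) from about $0.65$ to less than $0.07$.\par

The paper is organized as follows. Section~\ref{sec:prel} contains the notation. In Section~\ref{sec:energy} we build the multipliers and prove the inequality between quadratic forms. In Section~\ref{sec:orth} we obtain the orthogonality by a degree argument, and we deduce Theorem~\ref{main}.

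\begin{remark}
Set $\rho=\lambda_2/\lambda_1$. An inequality of H.~C.~Yang, see~\cite[Section~2]{ly}, gives $\lambda_3/\lambda_1\leq 1+\rho+\sqrt{2\rho-(1+\rho^2)/2}$. Together with~(\ref{sum}), it improves the upper bound in~(\ref{old}) to about $3.62$, and this is the best explicit value that we can extract from the literature. Concerning the tools, an inequality of the type~(\ref{form}) below was proved for the multipliers of the ball by Song and Zhang~\cite[Proposition~3.2]{sz}, see also~\cite[Proposition~2.1]{hszz1}, and deformations of those multipliers are used in~\cite{hszz2}. Folded competitors, combined with a degree argument, come from the study of Neumann and Robin eigenvalues by Girouard, Nadirashvili and Polterovich~\cite{gnp}, Bucur and Henrot~\cite{bh}, and Girouard and Laugesen~\cite{gl}. None of these results is needed in the proofs below.
\end{remark}

\subsection{Notation and preliminaries\label{sec:prel}}
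We write $z=(x,y)$ for the points of $\R^2$, $B_R$ for the open disk of radius $R$ centered at the origin, and $e^\perp$ for the rotation by $\pi/2$ of a vector $e\in\S^1$. Functions in $H^1_0(\Omega)$ are real valued and are extended by zero. The eigenvalues are repeated according to their multiplicity. They decrease when the set is enlarged, and $\lambda_j(t\Omega)=t^{-2}\lambda_j(\Omega)$ for $t>0$.

We fix an orthonormal basis of eigenfunctions $\{u_j\}$ in such a way that $u_1$ is positive on a connected component $\Omega_1$ of $\Omega$ and vanishes on the other ones. By expansion in this basis,
\begin{equation}\label{rayleigh}
\int_\Omega |Dv|^2\geq \lambda_3(\Omega)\int_\Omega v^2\qquad \hbox{if $v\in H^1_0(\Omega)$ and } \int_\Omega vu_1=\int_\Omega vu_2=0\,.
\end{equation}

In the whole paper we set
\[
k:=\frac{\sqrt 3}2\,,\qquad L:=\frac{\pi}{2k}\,,\qquad
\eta(y):=\left\{\begin{array}{ll} ky &\hbox{if $|y|\leq L$}\,,\\ \frac\pi2\,{\rm sgn}\,y &\hbox{if $|y|>L$}\,.\end{array}\right.
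\]
For $A\geq 9/16$ we call $\kappa(A)=k/2+\sqrt{A-9/16}$ the larger solution of
\begin{equation}\label{kappa}
\kappa^2-k\kappa+k^2=A\,,
\end{equation}
and we define the increasing function
\begin{equation}\label{defW}
W(A):=\kappa(A)^2=A-\frac 38+\sqrt{\frac 34\,A-\frac{27}{64}}\,.
\end{equation}
Since~(\ref{kappa}) can be written as $4A=3\kappa^2+(\kappa-2k)^2$, we have $W(A)\leq 4A/3$. This bound is almost attained when $A$ is close to $9/4$; more precisely,
\begin{equation}\label{lowW}
W\bigg(\frac 94+T\bigg)\geq 3+\frac 43\,T-\frac{T^2}{16}\qquad \forall\, T\geq -\frac 23\,.
\end{equation}
Indeed, for $A=9/4+T$ the equation~(\ref{kappa}) gives $T=(\kappa-2k)(\kappa+k)$, so that
\[
W(A)=\frac 43\,A-\frac{(\kappa-2k)^2}3=3+\frac 43\,T-\frac{T^2}{3(\kappa+k)^2}\,,
\]
and $\kappa+k=3\sqrt 3/4+\sqrt{T+27/16}\geq 4/\sqrt 3$ as soon as $T\geq -2/3$.

\section{The construction of the multipliers and the energy estimate\label{sec:energy}}

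The set $\Omega$ plays no role in this section. Our goal is to find a sufficiently large family of functions with the following property.

\begin{definition}
A Lipschitz function $\beta:\R\to[0,\pi]$ is called \emph{admissible} if the functions
\[
f(x,y):=\cos\beta(x)\,,\qquad g(x,y):=\sin\beta(x)\,\sin\eta(y)
\]
satisfy, for every $w\in H^1(\R^2)$,
\begin{equation}\label{form}
\int_{\R^2} |D(fw)|^2+|D(gw)|^2-\frac{13}4\,(f^2+g^2)w^2\leq \int_{\R^2} |Dw|^2-w^2\,.
\end{equation}
\end{definition}

If $\lambda_1(\Omega)=1$ and $w=u_1$, the right hand side of~(\ref{form}) vanishes. Hence~(\ref{est31}) will follow from~(\ref{rayleigh}) once $fu_1$ and $gu_1$ are orthogonal to $u_1$ and $u_2$. We begin with a one-dimensional criterion for admissibility.

\begin{lemma}\label{criterion}
Let $\beta:\R\to[0,\pi]$ be a $1$-Lipschitz function such that $J=\{\sin\beta>0\}$ is a finite union of disjoint bounded open intervals. Assume that there is a function $Q:J\to\R$, nondecreasing on each of these intervals, such that $Q\sin\beta$ is bounded and
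\begin{equation}\label{riccati}
Q'-Q^2+W\bigg(\frac{9/4-\beta'^2}{\sin^2\beta}\bigg)\geq\frac{13}4\qquad\hbox{a.e. in $J$}\,.
\end{equation}
Then $\beta$ is admissible.
\end{lemma}
\begin{proof}
Since $f$ and $g$ are bounded and Lipschitz, both sides of~(\ref{form}) are continuous on $H^1(\R^2)$, so we can assume that $w\in C^\infty_c(\R^2)$. We call $A(x)\geq 5/4$ the argument of $W$ in~(\ref{riccati}).

\step{I}{Reformulation of~(\ref{form}).}
Let $h(x,y)=\sin\beta(x)\cos\eta(y)$ and $\psi=hw$. The map $F=(f,g,h)$ takes values in the unit sphere, so almost everywhere
\[
|D(Fw)|^2=|Dw|^2+|DF|^2w^2\,,\qquad |DF|^2=\beta'^2+\eta'^2\sin^2\beta\,,\qquad (f^2+g^2)w^2=w^2-\psi^2\,.
\]
As a consequence, the right hand side of~(\ref{form}) minus the left hand side equals
\[
E:=\int_{\R^2}|D\psi|^2-\frac{13}4\,\psi^2+\bigg(\frac 94-\beta'^2-\eta'^2\sin^2\beta\bigg)w^2\,,
\]
and we must show that $E\geq 0$. Where $x\notin J$ we have $\psi=0$ and the integrand is nonnegative, hence it is enough to integrate on $J\times\R$.

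\step{II}{The estimate on vertical lines.}
Fix $x\in J$ at which $\beta$ is differentiable, and let $\kappa=\kappa(A(x))$. For $|y|>L$ we have $\psi=0$ and $\eta'=0$. For $|y|<L$, instead, (\ref{kappa}) gives
\[
\bigg(\frac 94-\beta'^2-\eta'^2\sin^2\beta\bigg)w^2=\big(A(x)-k^2\big)\frac{\psi^2}{\cos^2(ky)}=(\kappa^2-k\kappa)\,\frac{\psi^2}{\cos^2(ky)}\,.
\]
The function $\psi\tan(ky)$ is bounded in $(-L,L)$, and $\psi^2\tan(ky)\to 0$ as $y\to\pm L$. Expanding the square and integrating by parts, we then find
\[
0\leq\int_{-L}^L\big(\partial_y\psi+\kappa\tan(ky)\psi\big)^2\,dy=\int_{-L}^L(\partial_y\psi)^2+(\kappa^2-k\kappa)\frac{\psi^2}{\cos^2(ky)}-\kappa^2\psi^2\,dy\,.
\]
Integrating in $x$, and dropping the nonnegative contribution of $\{|y|>L\}$, we deduce
\begin{equation}\label{aftervert}
E\geq\int_{-L}^L\int_J(\partial_x\psi)^2+\bigg(W(A(x))-\frac{13}4\bigg)\psi^2\,dx\,dy\,.
\end{equation}
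Observe that $W(A)\psi^2$ is bounded, because $W(A)\leq 4A/3\leq 3/\sin^2\beta$.

\step{III}{The estimate on horizontal lines.}
Fix $y$, and let $x_1<x_2$ be two continuity points of $Q$ in the same component of $J$. Since $Q$ is nondecreasing there, the measure $dQ$ is larger than $Q'\,dx$. Thus, integrating by parts and using~(\ref{riccati}),
\[\begin{split}
0\leq\int_{x_1}^{x_2}(\partial_x\psi+Q\psi)^2\,dx
&\leq\int_{x_1}^{x_2}(\partial_x\psi)^2+(Q^2-Q')\psi^2\,dx+\Big[Q\psi^2\Big]_{x_1}^{x_2}\\
&\leq\int_{x_1}^{x_2}(\partial_x\psi)^2+\bigg(W(A)-\frac{13}4\bigg)\psi^2\,dx+\Big[Q\psi^2\Big]_{x_1}^{x_2}\,.
\end{split}\]
By assumption $|Q|\psi^2$ is bounded by a multiple of $\sin\beta$, so the last term vanishes when $x_1$ and $x_2$ tend to the endpoints of the component. Adding over the components, we obtain that the inner integral in~(\ref{aftervert}) is nonnegative, hence $E\geq 0$.
\end{proof}

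To solve~(\ref{riccati}) we take $\xi=-\cot\beta$ as the independent variable, so that $1+\xi^2=1/\sin^2\beta$, and we look for solutions with $\beta'=p(\xi)$ and $Q=q(\xi)$. This leads to the next lemma. All the decimal numbers in its proof are exact.

\begin{lemma}\label{explicit}
There exist two piecewise polynomial functions $p:\R\to[1/100,2/3]$ and $q:\R\to[0,+\infty)$ such that $q$ is nondecreasing, $q(\xi)/\sqrt{1+\xi^2}$ is bounded, and for all but finitely many $\xi\in\R$
\begin{equation}\label{ode}
(1+\xi^2)\,p\,q'-q^2+W\bigg(\Big(\frac 94-p^2\Big)(1+\xi^2)\bigg)\geq\frac{13}4\,.
\end{equation}
\end{lemma}
\begin{proof}
We define $p$ and $q$ separately on three regions.

\step{I}{The region $\xi\leq-0.29$.}
Here we set $q=0$ and $p=1/100$. The argument of $W$ in~(\ref{ode}) is at least $2.2499\cdot 1.0841>2.439$, and by~(\ref{defW})
\[
W(2.439)=2.064+\sqrt{1.407375}>2.064+1.186=\frac{13}4\,.
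\]

\step{II}{The region $-0.29<\xi\leq 0.6$.}
We split this region in four intervals. On each of them $q$ is the polynomial in the variable $r$ given in the table below, and $p=\frac 38\,q'$. The last two columns list the limits at the left and at the right endpoint.
\[
\begin{array}{c|c|c|c|c}
\hbox{interval} & r & q & \hbox{limits of $q$} & \hbox{limits of $q'$}\\ \hline
(-0.29,-0.2] & \xi+0.25 & 0.018+0.58r+3.3r^2 & 0.00008,\ 0.05525 & 0.316,\ 0.91\\
(-0.2,0] & \xi+0.1 & 0.159+1.15r+1.2r^2 & 0.056,\ 0.286 & 0.91,\ 1.39\\
(0,0.2] & \xi-0.1 & 0.429+1.48r+0.5r^2 & 0.286,\ 0.582 & 1.38,\ 1.58\\
(0.2,0.6] & \xi-0.4 & 0.91+1.67r+0.15r^2 & 0.582,\ 1.25 & 1.61,\ 1.73
\end{array}
\]
In particular $q$ is nondecreasing, its two jumps being upwards, and $1/100\leq p\leq 2/3$. The argument of $W$ in~(\ref{ode}) is $9/4+T$, where
\[
T:=\frac 94\,\xi^2-\frac 9{64}\,(1+\xi^2)q'^2\,.
\]
Inserting~(\ref{lowW}) in~(\ref{ode}) and multiplying by $16$, we see that it suffices to check that
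\begin{equation}\label{check}
T\geq-\frac 23\,,\qquad \Phi:=48\xi^2+3(1+\xi^2)q'^2-16q^2-4\geq T^2\,.
\end{equation}
On the four intervals, in the same order as above, $\Phi=\sum_{i=0}^4a_ir^i$ with the following coefficients.
\[
\begin{array}{c|c|c|c|c||c|c|c}
a_0 & a_1 & a_2 & a_3 & a_4 & |r|\leq & \Phi\geq & |T|\leq\\ \hline
0.067091 & -0.43518 & 169.0895 & -103.62 & -43.56 & 0.05 & 0.066 & 0.18\\
0.082679 & 0.4809 & 38.8427 & -31.056 & -5.76 & 0.1 & 0.08 & 0.28\\
0.172256 & -0.4344 & 17.4668 & -14.2 & -1 & 0.1 & 0.168 & 0.36\\
0.135772 & -0.05008 & 10.0943 & -4.794 & -0.09 & 0.2 & 0.135 & 0.35
\end{array}
\]
Let us justify the last two columns. In each row $|a_3r|+|a_4|r^2\leq a_2/5$, hence
\[
\Phi\geq a_0+a_1r+\frac 45\,a_2r^2\geq a_0-\frac{5a_1^2}{16a_2}\,,
\]
which gives the bound on $\Phi$. Moreover, since $0<q'<4$, the expression defining $T$ is increasing in $\xi^2$ and decreasing in $q'$. Therefore, if $m\leq\xi^2\leq M$ and $d_-\leq q'\leq d_+$ on the interval, then
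\[
\frac 94\,m-\frac 9{64}\,(1+m)d_+^2\leq T\leq\frac 94\,M-\frac 9{64}\,(1+M)d_-^2\,,
\]
and the values in the first table give the bound on $|T|$. The squares of the four bounds on $|T|$ are $0.0324$, $0.0784$, $0.1296$ and $0.1225$, so~(\ref{check}) holds on each interval.

\step{III}{The region $\xi>0.6$.}
Here we set $q=1.71\xi+0.224$, which tends to $1.25$ as $\xi\to 0.6$, and $p=2/3$. By~(\ref{defW}), the left hand side of~(\ref{ode}) minus $13/4$ equals
\[
\bigg(1.14+\frac{65}{36}\bigg)(1+\xi^2)-(1.71\xi+0.224)^2-\frac{29}8+\sqrt{\frac{65}{48}\,\xi^2+\frac{179}{192}}\,.
\]
Since $\frac{48}{65}\cdot 0.77^2+\frac{192}{179}\cdot 0.723^2<1$, by the Cauchy--Schwarz inequality the square root is at least $0.77\xi+0.723$. The whole expression is then at least $0.02\xi^2+0.003\xi-0.007$, which is positive for $\xi\geq 0.6$.
\end{proof}

The profile $\beta$ determined by $p$ is not symmetric. For the degree argument we need to join it to a symmetric one, and we do so by gradually replacing its left half with the reflection of its right half.

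\begin{definition}
For $0\leq\tau\leq\pi/2$, with the convention $\cot 0=+\infty$, we set
\[
\big(p_\tau(\xi),q_\tau(\xi)\big):=\left\{\begin{array}{ll}
\big(p(-\xi),-q(-\xi)\big)\quad &\hbox{if $\xi<-\cot\tau$}\,,\\
\big(p(\xi),q(\xi)\big) &\hbox{if $\xi\geq-\cot\tau$}\,,
\end{array}\right.
\qquad
X_\tau(\theta):=\int_{\pi/2}^\theta\frac{d\sigma}{p_\tau(-\cot\sigma)}\,.
\]
We call $\gamma_\tau:\R\to[0,\pi]$ the inverse of the increasing function $X_\tau:[0,\pi]\to\R$, extended by $0$ to the left of $X_\tau(0)$ and by $\pi$ to the right of $X_\tau(\pi)$.
\end{definition}

Each $\gamma_\tau$ is nondecreasing and $1$-Lipschitz, takes only the values $0$ and $\pi$ outside $[-50\pi,50\pi]$, and is strictly increasing on $\{0<\gamma_\tau<\pi\}$. Since $|X_\tau-X_{\tau'}|\leq 100|\tau-\tau'|$, the map $\tau\mapsto\gamma_\tau$ is continuous in the uniform norm. Finally, $p_{\pi/2}$ is even, so
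\begin{equation}\label{symm}
\gamma_{\pi/2}(-x)=\pi-\gamma_{\pi/2}(x)\qquad\forall\,x\in\R\,.
\end{equation}

\begin{corollary}\label{family}
For every $a,t\in\R$ and $0\leq\tau\leq\pi/2$, the functions $x\mapsto\gamma_\tau(x+t)$ and $x\mapsto\gamma_0(|x-a|+t)$ are admissible.
\end{corollary}
\begin{proof}
The inequality~(\ref{ode}) is preserved when $(p(\xi),q(\xi))$ is replaced by $(p(-\xi),-q(-\xi))$, so it holds for $(p_\tau,q_\tau)$. In addition $q_\tau$ is nondecreasing on $\R$, because $q$ is nondecreasing and nonnegative.

Let $\beta(x)=\gamma_\tau(x+t)$. Then $J$ is a bounded interval, on which we set $\xi=-\cot\beta$ and $Q=q_\tau(\xi)$. The function $Q$ is nondecreasing, and $Q\sin\beta=q_\tau(\xi)/\sqrt{1+\xi^2}$ is bounded. Outside a finite set we have
\begin{equation}\label{chain}
\beta'^2=p_\tau(\xi)^2\,,\qquad Q'=(1+\xi^2)\,p_\tau(\xi)\,q_\tau'(\xi)\,,
\end{equation}
so that~(\ref{riccati}) coincides with~(\ref{ode}), and Lemma~\ref{criterion} applies.

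Let now $\beta(x)=\gamma_0(|x-a|+t)$. Then $J$ consists of at most two bounded intervals, and we set $\xi=-\cot\beta$ and $Q={\rm sgn}(x-a)\,q(\xi)$. Again $Q\sin\beta$ is bounded and~(\ref{chain}) holds, with $\tau=0$. The function $Q$ is nondecreasing on each side of $a$, and if $a\in J$ its jump at $a$ is nonnegative because $q\geq 0$. Hence Lemma~\ref{criterion} applies in this case too.
\end{proof}

\section{The orthogonality conditions and the proof of~(\ref{est31}) and~(\ref{est62})\label{sec:orth}}

We now show that the family of Corollary~\ref{family} is large enough. Let $\Omega\subseteq B_R$ be a nonempty open set, and call $s_0=-R-\pi/2$. For $s\in[s_0,R]$ and $t\in\R$ we define the admissible function
\[
\beta_{s,t}(x):=\left\{\begin{array}{ll}
\gamma_{-R-s}(x+R+t)\quad &\hbox{if $s_0\leq s<-R$}\,,\\
\gamma_0(|x-s|+t) &\hbox{if $-R\leq s\leq R$}\,.
\end{array}\right.
\]
Thus, as $s$ increases, the symmetric profile is first deformed into $\gamma_0$, and then a fold sweeps across $[-R,R]$. Given also $e\in\S^1$ and $b\in\R$, we set
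\begin{equation}\label{deffg}
f(z):=\cos\beta_{s,t}(z\cdot e)\,,\qquad g(z):=\sin\beta_{s,t}(z\cdot e)\,\sin\eta(z\cdot e^\perp-b)\,.
\end{equation}
These functions satisfy~(\ref{form}), since that inequality is invariant under rigid motions. Moreover, since $|x+R|=x+R$ for $|x|\leq R$, their restrictions to $B_R$ depend continuously on $(e,s,t,b)$ in the uniform norm.

\begin{lemma}\label{orth}
There exist $e\in\S^1$, $s\in[s_0,R]$ and $t,b\in\R$ such that the functions in~(\ref{deffg}) satisfy
\begin{equation}\label{four}
\int_\Omega fu_1^2=\int_\Omega gu_1^2=\int_\Omega fu_1u_2=\int_\Omega gu_1u_2=0\,.
\end{equation}
\end{lemma}
\begin{proof}
The second condition in~(\ref{four}) may not determine $b$ uniquely. For this reason we fix $\eps>0$, and we replace the first two conditions with
\begin{equation}\label{two}
\int_\Omega fu_1^2=0\,,\qquad \int_\Omega gu_1^2=\eps b\,.
\end{equation}

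\step{I}{For every $(e,s)$ the system~(\ref{two}) has a unique solution $(t,b)$, which is continuous in $(e,s)$.}
The first integral does not depend on $b$, and it is continuous and nonincreasing in $t$. Calling $t_0=2R+50\pi$, it equals $1$ for $t\leq-t_0$ and $-1$ for $t\geq t_0$, so it vanishes for some $t\in[-t_0,t_0]$. For such a $t$ the function $f$ has a zero in the connected set $\Omega_1$. In a neighborhood of that point $f$ is strictly decreasing in $t$, because every $\gamma_\tau$ is strictly increasing where it is close to $\pi/2$. Since $u_1>0$ on $\Omega_1$, it follows that $t$ is unique.

Once $t$ is fixed, $\int_\Omega gu_1^2-\eps b$ is continuous and strictly decreasing in $b$. It is positive for $b=-R$ and negative for $b=R$, hence it has a unique zero, which lies in $[-R,R]$. The continuity of $(t,b)$ follows from its uniqueness and boundedness.

\step{II}{Two symmetries.}
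With $(t,b)$ given by Step~I, we define the continuous map $V:\S^1\times[s_0,R]\to\C$ by
\[
V(e,s):=\int_\Omega(f+ig)\,u_1u_2\,.
\]
We claim that
\begin{equation}\label{twosymm}
V(-e,s_0)=-V(e,s_0)\,,\qquad V(e,R)=\overline{V(-e,-R)}\,.
\end{equation}
Let $s=s_0$. By~(\ref{symm}), and since $\eta$ is odd, replacing $(e,t,b)$ with $(-e,-2R-t,-b)$ changes $(f,g)$ into $(-f,-g)$. This preserves~(\ref{two}), so the first identity follows from the uniqueness in Step~I. Next, on $B_R$ we have $|z\cdot e-R|=|z\cdot(-e)+R|$. Hence replacing $(e,R,t,b)$ with $(-e,-R,t,-b)$ changes $(f,g)$ into $(f,-g)$. This also preserves~(\ref{two}), and the second identity follows.

\step{III}{Conclusion.}
Suppose that $V$ never vanishes. Then all the closed curves $e\mapsto V(e,s)$ have the same winding number $n$ around the origin. By the first identity in~(\ref{twosymm}) one of these curves is an odd map, so $n$ is odd. The second identity gives $n=-n$, because the rotation $e\mapsto-e$ preserves the winding number and the complex conjugation changes its sign. This is a contradiction.

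Therefore, for every $\eps>0$ there is a point $(e,s,t,b)$ in the compact set $\S^1\times[s_0,R]\times[-t_0,t_0]\times[-R,R]$ at which~(\ref{two}) and the last two conditions in~(\ref{four}) hold. Any limit of these points as $\eps\to 0$ satisfies~(\ref{four}).
\end{proof}

It only remains to put the two ingredients together.

\begin{proof}[Proof of Theorem~\ref{main}, first part]
We prove~(\ref{est31}). Assume first that $\Omega$ is bounded, and rescale it so that $\lambda_1(\Omega)=1$. Let $f$ and $g$ be given by Lemma~\ref{orth}. They are bounded and Lipschitz, so $fu_1$ and $gu_1$ belong to $H^1_0(\Omega)$. Applying~(\ref{rayleigh}) to these two functions, and then~(\ref{form}) with $w=u_1$, we get
\[\begin{split}
\bigg(\lambda_3(\Omega)-\frac{13}4\bigg)\int_\Omega(f^2+g^2)u_1^2
&\leq\int_\Omega|D(fu_1)|^2+|D(gu_1)|^2-\frac{13}4\,(f^2+g^2)u_1^2\\
&\leq\int_\Omega|Du_1|^2-u_1^2=0\,.
\end{split}\]
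The zero set of $f$ consists of at most two lines, so the first integral is positive and $\lambda_3(\Omega)\leq 13/4$.

If $\Omega$ is unbounded, for every large $R$ we have $\lambda_3(\Omega)\leq\lambda_3(\Omega\cap B_R)\leq\frac{13}4\,\lambda_1(\Omega\cap B_R)$. Since $C^\infty_c(\Omega)$ is dense in $H^1_0(\Omega)$, $\lambda_1(\Omega\cap B_R)$ converges to $\lambda_1(\Omega)$ as $R\to\infty$, and~(\ref{est31}) follows.
\end{proof}

The passage to~(\ref{est62}) is the nodal domain argument of Ashbaugh and Benguria~\cite{ab93}.

\begin{proof}[Proof of Theorem~\ref{main}, second part]
If $u_2$ changes sign, let $\Omega^\pm=\{\pm u_2>0\}$. Otherwise $u_2$ vanishes on $\Omega_1$, being orthogonal to $u_1$, and we let $\Omega^+=\Omega_1$ and $\Omega^-=\Omega\setminus\Omega_1$. In both cases $\Omega^+$ and $\Omega^-$ are disjoint open subsets of $\Omega$ with $\lambda_1(\Omega^\pm)\leq\lambda_2(\Omega)$. By the min-max principle and~(\ref{est31}),
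\[
\lambda_6(\Omega)\leq\max\big\{\lambda_3(\Omega^+),\lambda_3(\Omega^-)\big\}\leq\frac{13}4\,\lambda_2(\Omega)\,,
\]
which is~(\ref{est62}). Finally, the eigenvalues of the rectangle with sides $\sqrt 8$ and $\sqrt 3$ are the numbers $\pi^2(3i^2+8j^2)/24$ with integers $i,j\geq 1$, so the first three are proportional to $11$, $20$ and $35$. Hence $\lambda_3/\lambda_1=35/11$ for this rectangle, and $\lambda_6/\lambda_2=35/11$ for the union of two disjoint copies of it.
\end{proof}

\begin{remark}
The estimate~(\ref{est31}) holds also for the operator $-\Delta+U$ with Dirichlet conditions, for any bounded potential $U\geq 0$. Indeed, Lemma~\ref{orth} is unchanged, and since $f^2+g^2\leq 1$ we can add $\int U(f^2+g^2)w^2$ to the left hand side of~(\ref{form}) and $\int Uw^2$ to the right hand side.
\end{remark}

We end with a comment on the constant. In view of the computations in~\cite{ly}, we do not expect $13/4$ to be optimal. The functions of Lemma~\ref{explicit} leave a little room in~(\ref{ode}), but the main restriction seems to be the ansatz itself, in which $f$ depends on one variable and $g$ is a product. For an optimal set the natural multipliers would be $u_3/u_1$ and $u_4/u_1$, and there is no reason for them to have this form.

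\end{document}
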